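\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}

\title{Optimal Dimensionality Reduction for Planar\\ and Minor-Free Metrics in $\ell_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of coordinates needed to embed an $n$-point planar metric into $\ell_\infty$ with distortion $D$. We determine it up to a constant factor for every fixed $D>1$ other than $D=2$. The same answer holds for $K_h$-minor-free metrics, for every fixed $h\ge5$.
\medskip

\noindent (a) For $1<D<2$ the answer is $\Theta(\log^2 n)$. This resolves, for every fixed $\eps$, the question of Filtser, Gottlieb and Krauthgamer on embedding planar graphs with distortion $1+\eps$, where to our knowledge no polylogarithmic bound was known. At each scale we describe the points by non-negative sparse vectors, compress these with the max-pooling map of Silwal, Woodruff and Zhang, and take the distances to the fibers of that map as coordinates. The constant in our bound is exponential in a power of $1/\eps$, and we show that this is unavoidable.
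\medskip

\noindent (b) For $D>2$ the answer is $\Theta(\log n)$. Logarithmic dimension was previously known for distortion $3+\eps$. By (a), the constant $2$ cannot be lowered.
\end{abstract}

\tableofcontents

\section{Introduction}

Embedding a metric into a low-dimensional normed space replaces a table of distances by one short vector per point. The norm $\ell_\infty$ is a natural host, since it contains every $n$-point metric isometrically in $n$ dimensions. For general metrics little can be saved: any distortion below $3$ requires $\Omega(n)$ dimensions \cite{Mat96}. Structured metrics do much better. Trees embed isometrically in $O(\log n)$ dimensions \cite{LLR95}, and doubling metrics embed in $O(\log n)$ dimensions with any fixed distortion $1+\eps$ \cite{Nei16}.

A recent addition to this list is due to Silwal, Woodruff and Zhang \cite{SWZ25}. They embed any $n$ non-negative $s$-sparse vectors of $\ell_\infty$ isometrically in $O(s\log n)$ dimensions, by concatenating independent copies of the following map.

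\begin{definition}[Max-Pooling Map \cite{SWZ25}]\label{def:pool}
Let $\mathcal P$ be a finite set and let $g:\mathcal P\to[m]$ be uniformly random. For $z\in\R_{\ge0}^{\mathcal P}$, define $\mathrm{pool}_g(z)\in\R^m$ by
\[ \mathrm{pool}_g(z)_i=\max\{z(P): g(P)=i\}, \]
where an empty maximum is $0$.
\end{definition}

Their analysis pairs a guarantee that holds for \emph{every} input, whatever the collisions, with one that holds when the relevant coordinates avoid collisions. We apply this idea to shortest-path metrics of planar and minor-free graphs, which are not considered in \cite{SWZ25}.

Planar metrics have $(1+\eps)$-approximate distance labels of polylogarithmic size \cite{Tho04}, but decoding these labels is not a norm computation. Embeddings have lagged behind. An isometric embedding of a cycle already needs $\Omega(n)$ dimensions \cite{LLR95}. Krauthgamer, Lee, Mendel and Naor \cite{KLMN05} obtained $O(\log n)$ dimensions with a large constant distortion, and Filtser \cite{Fil25} lowered the distortion to $3+\eps$. We know of no earlier polylogarithmic bound for distortion $3$ or less. Our first question was posed by Filtser, Gottlieb and Krauthgamer \cite{FGK24}.

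\begin{quote}
\textit{(Q1) How many dimensions of $\ell_\infty$ do planar metrics need at distortion $1+\eps$?}
\end{quote}

We will see that the answer is polylogarithmic, yet larger than for trees and doubling metrics. The dimension must therefore drop somewhere between distortion $1$ and distortion $3+\eps$, which leads to a second question.

\begin{quote}
\textit{(Q2) At what distortion do $O(\log n)$ dimensions start to suffice?}
\end{quote}

\section{Our Contributions}

Graphs are finite and connected, with positive edge lengths. A \emph{$K_h$-minor-free metric} $(X,d)$ is a set of vertices of a $K_h$-minor-free graph, equipped with the shortest-path distance. We assume $h\ge4$, and planar metrics are covered by $h=5$. We write $n=|X|\ge2$; the graph itself may be much larger. A map $F$ has \emph{distortion $D$} if, after scaling,
\[ d(x,y)/D\le\|F(x)-F(y)\|\le d(x,y)\qquad\text{for all }x,y\in X. \]
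Logarithms are in base $2$. Table \ref{tab:results} summarizes the results.

\begin{table}[ht]
\centering
{\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|c|c|c|c}
\textbf{Distortion} & \textbf{Prior upper} & \textbf{Prior lower} & \textbf{This paper} & \textbf{Theorems}\\ \hline
$1<D<2$ & $O(n)$ & $\Omega(\log n)$ & $\Theta(\log^2n)$ & \ref{thm:near}, \ref{thm:logsq}\\
$D=2$ & $O(n)$ & $\Omega(\log n)$ & $O(\log^2n)$ & \ref{thm:near}\\
$2<D\le3$ & $O(n)$ & $\Omega(\log n)$ & $\Theta(\log n)$ & \ref{thm:two}\\
$D>3$ & $O(\log n)$ \cite{Fil25} & $\Omega(\log n)$ & -- & --
\end{tabular}}
\caption{Worst-case dimension for embedding $n$-point planar metrics into $\ell_\infty$ with fixed distortion $D$. The same bounds hold for $K_h$-minor-free metrics with fixed $h\ge5$.}
\label{tab:results}
\end{table}

\subsection{Question 1: Nearly isometric embeddings}

\begin{theorem}\label{thm:near}
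For every $\eps\in(0,1)$, every $n$-point $K_h$-minor-free metric embeds into $\ell_\infty^k$ with distortion $1+\eps$ and
\[ k\le 2^{(h/\eps)^{O(h)}}\log^2n. \]
\end{theorem}

The bound does not depend on the edge lengths or on the size of the graph. Three lower bounds explain its form.

\paragraph{$\bullet$ Both logarithms are necessary.} This is true for every distortion below $2$.

\begin{theorem}\label{thm:logsq}
Let $1\le D<2$ and $\eta=2/D-1$. For every $n\ge16$ there is a planar graph on at most $n$ vertices for which any embedding into $\ell_\infty^k$ with distortion $D$ has
\[ k\ge\frac{2\eta^2}{\log(1+1/\eta)}\left\lfloor\frac{\log n}{4}\right\rfloor^2 . \]
\end{theorem}

\paragraph{$\bullet$ Exponential dependence on $1/\eps$ is necessary.} This separates embeddings from the labels of \cite{Tho04}, whose size is polynomial in $1/\eps$.

\begin{theorem}\label{thm:eps}
For every integer $t\ge1$ there is a planar graph on fewer than $2^{t+2}$ vertices for which any embedding into $\ell_\infty^k$ with distortion $1+\frac1{4t+1}$ has $k\ge2^t/(4t+2)$.
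\end{theorem}

\paragraph{$\bullet$ The dependence on $h$ is at least exponential.}

\begin{theorem}\label{thm:h}
For every even $t\ge4$ there is a $K_{t+2}$-minor-free graph on at most $2^t$ vertices for which any embedding into $\ell_\infty^k$ with distortion less than $2$ has $k\ge\frac12\binom{t}{t/2}$.
\end{theorem}

\subsection{Question 2: The threshold for logarithmic dimension}

\begin{theorem}\label{thm:two}
For every $\eps\in(0,1)$, every $n$-point $K_h$-minor-free metric embeds into $\ell_\infty^k$ with distortion $2+\eps$ and $k\le(h/\eps)^{O(h)}\log n$.
\end{theorem}

By Theorem \ref{thm:logsq}, the constant $2$ is optimal. So is the factor $\log n$, by the usual volume argument: the $n-1$ leaves of a unit star map to a $(2/D)$-separated subset of a cube of side $2$, whence $n-1\le(1+D)^k$.

\subsection{An Application of Our Embedding}

Theorem \ref{thm:near} also determines when planar metrics embed almost isometrically into $\ell_p$ for $p\ge2$. This happens exactly when $p$ grows faster than $\log\log n$ (Corollary \ref{cor:lp}).

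\section{Technical Overview}

\subsection{Overview: Distortion $1+\eps$}

The function $d(\cdot,u)$ preserves every distance from $u$, but we cannot afford a coordinate for each point. The function $d(\cdot,U)$ serves a whole set $U$ and is still $1$-Lipschitz. It nearly preserves the distance from $u\in U$ to $v$ provided that no other member of $U$ is much closer to $v$. The set $U$ may contain most of the points, so we cannot exclude its members one at a time by a union bound.

At a fixed scale, distances in a minor-free graph can be routed approximately through small hubs, with a bounded number of hubs per point. We record how close a point is to each of its hubs in a non-negative sparse vector, and let $U$ consist of all points whose max-pooled vector equals that of $u$. Suppose that $u'\in U$ is close to $v$ through a hub $P$. Collisions can only raise a maximum, so $u'$ has a large value in the bucket of $P$, and hence so does $u$. If the few hubs of $u$ and $v$ avoid collisions, then this value of $u$ comes from $P$ itself, and $u$ is close to $v$ as well. A single event of constant probability thus controls all of $U$.

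One logarithm pays for repeating the hash. The other pays for the scales, of which only $O(\log n)$ need separate coordinates.

\subsection{Overview: The Threshold at Distortion $2$}

In the diamond graph, a $1$-Lipschitz function can separate the two middle vertices of a typical diamond at only a constant number of the $\Theta(\log n)$ levels. We join the middle vertices of every diamond by polynomially many paths. Below distortion $2$, telling these paths apart takes $\Omega(\log n)$ coordinates, \emph{each} of which separates the middle vertices. The two logarithms therefore multiply.

Above distortion $2$, it is enough to place a positive bump of height about $d(u,v)/4$ at $u$ and a negative one at $v$. We arrange the points in clusters whose bumps are disjoint, so that each cluster can choose its signs freely. A cluster holding a large share of the nearby points needs few signs, and these counts telescope over the scales. Pairs that fall in one cluster are handled by a bounded number of distance functions per scale.

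\subsection{Open Problems}

\begin{enumerate}
\item At distortion exactly $2$, our bounds leave the dimension between $\log n$ and $\log^2n$. What is its order?
\item For planar metrics, the factor depending on $\eps$ is at least $2^{\Omega(1/\eps)}$, and our proof gives $2^{O(\eps^{-5}\log(1/\eps))}$ as $\eps\to0$. Is the lower bound tight?
\item The question in \cite{FGK24} also singles out treewidth $2$. Theorem \ref{thm:near} covers these graphs, but the examples of Theorem \ref{thm:logsq} have treewidth $3$. Does $O_\eps(\log n)$ suffice for treewidth $2$?
\end{enumerate}

\section{Related Works}

\paragraph{Embeddings into $\ell_\infty$.} The closest works are \cite{KLMN05} and \cite{Fil25}. Indexing coordinates by the logarithm of the number of nearby points is the measured descent idea of \cite{KLMN05}. Signed bumps on clusters, with signs taken from variable-length codes, are used in \cite{Fil25}. Lemma \ref{lem:signs} combines these two ideas, and the improvement from $3$ to $2$ comes from Lemma \ref{lem:stars}. Lemma \ref{lem:window} is a version of the standard device for removing the aspect ratio.

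\paragraph{Sparsity of minor-free metrics.} Lemma \ref{lem:partition} is, up to the form of the bound, the theorem of Bourneuf and Pilipczuk on metric weak coloring numbers \cite{BP25}. It rests on the cop decomposition of \cite{AGGNT19} and its buffered version \cite{CCLMST24}. We include a proof along those lines to keep the paper self-contained. Assigning each point to the earliest element of its ball is a familiar way to obtain covers from such an order \cite{GKS17}. The graph in Theorem \ref{thm:eps} is a weighted variant of the long ladders of Soko\l owski \cite{Sok21} and of \cite{BP25}.

\paragraph{Other host norms.} The diamond inequality in Section \ref{sec:lower} is the one behind the Euclidean lower bound of Newman and Rabinovich \cite{NR03}; see also \cite{LN04}. A recent preprint shows that planar metrics embed into $L_1$ with constant distortion \cite{OAI26}. There, however, constant distortion requires polynomial dimension \cite{BC05}.

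\section{Preliminaries}

Consider a linearly ordered partition of the vertices of a graph. A vertex $x$ \emph{$R$-reaches} a part $P$ if some walk of length at most $R$ leads from $x$ to a vertex of $P$ and meets no part earlier than $P$. The following lemma is proved in Appendix \ref{app}. Subdividing edges does not change the distances in $X$.

\begin{lemma}\label{lem:partition}
Let $G$ be $K_h$-minor-free and $0<\delta\le R$. Some subdivision of $G$ has an ordered partition of its vertices such that
\begin{enumerate}
\item any two vertices of a part are joined inside that part by a path of length at most $\delta$, and
\item every vertex $R$-reaches at most $2h(8hR/\delta)^h$ parts.
\end{enumerate}
\end{lemma}

In this section and the next two, $1/\eps$ is an integer, $\eps\le1/20$, and $M=n/\eps$. We will obtain distortions $1+20\eps$ and $2(1+20\eps)$, so the theorems follow by rescaling $\eps$. We first reduce to a polynomial range of distances.

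\begin{lemma}\label{lem:window}
Let $\theta>3\eps$. Suppose that for every $\rho>0$ there is a $1$-Lipschitz map $F_\rho:X\to\ell_\infty^k$ with
\[ \|F_\rho(x)-F_\rho(y)\|_\infty\ge\theta\,d(x,y)\qquad\text{whenever }\rho<d(x,y)\le M\rho. \]
Then $X$ embeds into $\ell_\infty^{3k}$ with distortion $(1+2\eps)/(\theta-3\eps)$.
\end{lemma}

\begin{proof}
Fix $j\in\mathbb Z$ and let $\rho=M^j$. In each coordinate of $F_\rho$, sort the values and consider the gaps between consecutive ones. Shrink each gap of length at most $\rho/M$ to $0$, shrink each gap longer than $M\rho$ to $M\rho$, and translate the least value to $0$. The resulting map $E_j$ is $1$-Lipschitz and has three further properties.
\begin{itemize}
\item Its coordinates lie in $[0,nM\rho]=[0,\eps M^{j+2}]$.
\item If $d(x,y)\le M^{j-1}$, then $E_j(x)=E_j(y)$.
\item If $M^j<d(x,y)\le M^{j+1}$, then $\|E_j(x)-E_j(y)\|_\infty\ge(\theta-\eps)d(x,y)$. Indeed, no gap between the values of $x$ and $y$ exceeds $M\rho$, and the short gaps total at most $n\rho/M=\eps\rho$.
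\end{itemize}
Concatenate the three sums $\sum_{j\equiv r\ (\mathrm{mod}\ 3)}E_j$. They converge by the first two properties.

Fix $x\ne y$ and a residue $r$, and let $j\equiv r$ be largest with $M^{j-1}<d(x,y)$. Larger indices contribute nothing to the difference between $x$ and $y$. Smaller ones contribute at most $\sum_{i\le j-3}\eps M^{i+2}\le2\eps\,d(x,y)$. Hence the difference has norm at most $(1+2\eps)d(x,y)$. For one residue we have $M^j<d(x,y)\le M^{j+1}$, and there the norm is at least $(\theta-3\eps)d(x,y)$.
\end{proof}

\section{Upper Bound for Distortion $1+\eps$}

Fix a scale $R$ and apply Lemma \ref{lem:partition} with $\delta=\eps R$. Let $\mathcal P$ be the set of parts, and put $J=1/\eps$ and $s=2h(8hJ)^h$.

\begin{definition}[Hub vectors]
For $x\in X$ and $P\in\mathcal P$, let $a_x(P)=\lceil d(x,P)/\delta\rceil$ and
\[ z_x(P)=\begin{cases}J+1-a_x(P)&\text{if $x$ $R$-reaches $P$,}\\ 0&\text{otherwise.}\end{cases} \]
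\end{definition}

If $x$ $R$-reaches $P$, then $0\le a_x(P)\le J$. Thus $z_x$ has entries in $\{0,\dots,J+1\}$, its support $L(x)$ is the set of parts that $x$ $R$-reaches, and $|L(x)|\le s$.

\begin{lemma}\label{lem:hubs}
Let $x,y\in X$.
\begin{enumerate}
\item Every part $P$ satisfies $d(x,y)\le\delta\,(a_x(P)+a_y(P)+1)$.
\item If $d(x,y)\le R$, then some $P\in L(x)\cap L(y)$ satisfies $\delta\,(a_x(P)+a_y(P))\le d(x,y)+2\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement holds because $P$ has diameter at most $\delta$. For the second, let $P$ be the earliest part met by a shortest path from $x$ to $y$. Both ends $R$-reach $P$ along this path, and $d(x,P)+d(y,P)\le d(x,y)$. Rounding adds at most $2\delta$.
\end{proof}

\begin{definition}[Base mapping]\label{def:base}
Take $g$ as in Definition \ref{def:pool}, with $m=4s^2$. Partition $X$ into \emph{fibers} according to the value of $\mathrm{pool}_g(z_x)$. The map $f_g$ has one coordinate $x\mapsto d(x,U)$ for each fiber $U$.
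\end{definition}

\begin{lemma}\label{lem:base}
The base mapping has the following properties.
\begin{enumerate}
\item For every $g$, it is $1$-Lipschitz and has at most $(m(J+2))^s$ coordinates.
\item If $u,v\in X$ and $d(u,v)\le R$, then
$\Pr\big(\|f_g(u)-f_g(v)\|_\infty\ge d(u,v)-3\delta\big)\ge1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The distance to a set is $1$-Lipschitz. A pooled vector is an $s$-sparse element of $\{0,\dots,J+1\}^m$, so it is specified by $s$ pairs of a position and a value. This proves (1).

For (2), the function $g$ is injective on $L(u)\cup L(v)$ except with probability at most $\binom{2s}2/m<1/2$. Assume that it is injective, and let $U$ be the fiber of $u$. Since $d(u,U)=0$, it suffices to show that $d(u',v)\ge d(u,v)-3\delta$ for every $u'\in U$.

This is clear if $d(u',v)>R$. Otherwise, take $P\in L(u')\cap L(v)$ from Lemma \ref{lem:hubs}(2). Then
\[ \mathrm{pool}_g(z_u)_{g(P)}=\mathrm{pool}_g(z_{u'})_{g(P)}\ge z_{u'}(P)>0. \]
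So some $Q\in L(u)$ has $g(Q)=g(P)$ and $z_u(Q)\ge z_{u'}(P)$. As $P\in L(v)$, injectivity gives $Q=P$, and therefore $a_u(P)\le a_{u'}(P)$. By Lemma \ref{lem:hubs}(1),
\[ d(u,v)\le\delta\,(a_u(P)+a_v(P)+1)\le\delta\,(a_{u'}(P)+a_v(P)+1)\le d(u',v)+3\delta.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:near}]
Concatenate $\lceil2\log n\rceil$ independent base mappings. A fixed pair fails in all of them with probability at most $n^{-2}$. Hence for some outcome, every pair with $R/2<d(u,v)\le R$ is mapped to distance at least $d(u,v)-3\eps R\ge(1-6\eps)d(u,v)$.

Given $\rho$, concatenate such maps for $R=2^i\rho$ with $1\le i\le\lceil\log M\rceil$. The hypothesis of Lemma \ref{lem:window} then holds with $\theta=1-6\eps$. We obtain distortion $(1+2\eps)/(1-9\eps)\le1+20\eps$ in dimension at most
\[ 3\lceil\log M\rceil\,\lceil2\log n\rceil\,(m(J+2))^s\le2^{O(s\log s)}\log^2n. \]
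Since $s=2h(8h/\eps)^h$, the theorem follows.
\end{proof}

\section{Upper Bound for Distortion $2+\eps$}

\begin{definition}
An \emph{$\alpha$-system} is a family of non-empty subsets of $X$, called clusters, such that each cluster has diameter at most $13\alpha$ and distinct clusters are at distance more than $2\alpha$.
\end{definition}

The first lemma handles one scale with a number of sets and systems that does not depend on $n$.

\begin{lemma}\label{lem:stars}
Let $\alpha>0$ and $s=2h(80h/\eps)^h$. There are at most $s$ subsets of $X$ and at most $s^2$ $\alpha$-systems such that every pair $u,v\in X$ with $d(u,v)\ge4\alpha$ satisfies one of the following.
\begin{enumerate}
\item One of the subsets, $U$, has $|d(u,U)-d(v,U)|\ge(2-\eps)\alpha$.
\item In one of the systems, $u$ and $v$ belong to two distinct clusters.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:partition} with $\delta=\eps\alpha$ and $R=10\alpha$. For $x\in X$, let $c(x)$ be the earliest part that has a vertex within distance $\alpha$ of $x$. The set $W_P=\{x\in X:c(x)=P\}$ has diameter at most $(2+\eps)\alpha$. Let $\Gamma$ be the graph on the parts $P$ with $W_P\ne\emptyset$, in which distinct $P,Q$ are adjacent when $d(W_P,W_Q)\le2\alpha$.

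Suppose that $P,Q$ are adjacent, as witnessed by $x\in W_P$ and $y\in W_Q$. Follow shortest paths from $P$ to $x$, from $x$ to $y$, and from $y$ to $Q$. This walk has length at most $4\alpha$, and each of its vertices is within $\alpha$ of $x$ or of $y$. It therefore meets no part earlier than both $P$ and $Q$.

Fix a vertex in each part. Color the parts in order, giving $Q$ a color different from those of the earlier parts that its fixed vertex $R$-reaches. That vertex also reaches $Q$, so $s$ colors suffice. The coloring has the following property.
\begin{quote}
$(*)$ If a path in $\Gamma$ has one or two edges and its earliest part is one of its ends, then its two ends have different colors.
\end{quote}
Indeed, start at the fixed vertex of the later end and follow the walks above, connecting them inside the parts. This reaches the earliest part within length $8\alpha+2\delta\le R$ and meets no earlier part. In particular, the coloring of $\Gamma$ is proper.

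For colors $a,b$, possibly equal, let $\Gamma_{ab}$ be the subgraph induced by the parts of these colors. Let $P$ be the earliest part of a component of $\Gamma_{ab}$. A part at distance $2$ from $P$ in this component would need a third color, by $(*)$. So the component is a star centered at $P$, possibly without leaves, and all its leaves have the other color. For each component, form the cluster $\bigcup W_Q$ over its parts $Q$. Its diameter is at most $3(2+\eps)\alpha+4\alpha\le13\alpha$, and different components give clusters more than $2\alpha$ apart. This defines one $\alpha$-system for each pair of colors. The subsets are the non-empty sets $U_a=\{x\in X:c(x)\text{ has color }a\}$.

Now let $d(u,v)\ge4\alpha$. Then $P=c(u)$ and $Q=c(v)$ are distinct. Let $a$ and $b$ be their colors. If $P$ and $Q$ lie in different components of $\Gamma_{ab}$, then (2) holds. Otherwise $a\neq b$, since $\Gamma_{aa}$ has no edges. So one of them, say $P$, is the center of a star and $Q$ is a leaf.

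Consider any $x\in U_a$. If $c(x)=P$, then $d(x,v)\ge d(u,v)-(2+\eps)\alpha\ge(2-\eps)\alpha$. If $c(x)\ne P$, then $c(x)$ is not adjacent to the leaf $Q$, so $d(x,v)>2\alpha$. Since $u\in U_a$, statement (1) holds.
\end{proof}

The second lemma treats one system at each of $T$ scales, at a cost that is additive in $T$ and $\log n$.

\begin{lemma}\label{lem:signs}
Let $\alpha_1,\dots,\alpha_T>0$ satisfy $\alpha_{i+1}\ge(51/\eps)\alpha_i$, and let $\mathcal W_i$ be an $\alpha_i$-system. There is a $1$-Lipschitz map $F:X\to\ell_\infty^k$ with $k\le\log n+2T$ such that
\[ \|F(u)-F(v)\|_\infty\ge2(1-\eps)\alpha_i \]
whenever $u,v$ lie in distinct clusters of $\mathcal W_i$ and $d(u,v)\le5\alpha_i$.
\end{lemma}

\begin{proof}
We regard clusters from different levels as distinct objects. For $W\in\mathcal W_i$, define
\begin{align*}
\mu_c(W)&=|\{x\in X:d(x,W)\le c\alpha_i\}|,\\
\varphi_W(x)&=\max\{0,\ (1-\eps)\alpha_i-d(x,W)\},\\
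I(W)&=\big\{t\in\mathbb Z:\lfloor\log\mu_1(W)\rfloor\le t-2i\le\lfloor\log\mu_{37}(W)\rfloor+1\big\}.
\end{align*}
All these intervals lie in $[2,\log n+2T+1]$. We will choose signs $\sigma_W(t)\in\{\pm1\}$ for $t\in I(W)$ and set
\[ F_t=\sum_{W:\,t\in I(W)}\sigma_W(t)\,\varphi_W . \]

\noindent\textbf{Part \#1: Every choice of signs gives a $1$-Lipschitz map.} Let $W\in\mathcal W_i$ and $W'\in\mathcal W_j$ be distinct clusters whose intervals meet. We claim that
\begin{equation}\label{eq:far}
d(W,W')\ge(1-\eps)(\alpha_i+\alpha_j).
\end{equation}
This is clear if $i=j$. Suppose that $j<i$ and \eqref{eq:far} fails. A point within $37\alpha_j$ of $W'$ is then within
\[ 37\alpha_j+13\alpha_j+(1-\eps)(\alpha_i+\alpha_j)\le(1-\eps)\alpha_i+51\alpha_j\le\alpha_i \]
of $W$. Hence $\mu_{37}(W')\le\mu_1(W)$. As $2j+1<2i$, the interval $I(W')$ ends before $I(W)$ begins, a contradiction.

By \eqref{eq:far}, at each point at most one summand of $F_t$ is non-zero. If $\varphi_W(x)>0$ and $\varphi_{W'}(y)>0$ for two distinct summands, then
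\[ |F_t(x)-F_t(y)|\le(1-\eps)(\alpha_i+\alpha_j)-d(x,W)-d(y,W')\le d(x,y), \]
again by \eqref{eq:far}. In all other cases at most one summand is involved, and it is $1$-Lipschitz.
\medskip

\noindent\textbf{Part \#2: Choosing the signs.} Call distinct $W,W'\in\mathcal W_i$ \emph{neighbors} if $d(W,W')\le5\alpha_i$. Each point of one is then within $18\alpha_i$ of the other. The $\alpha_i$-neighborhoods of the clusters of $\mathcal W_i$ are disjoint. It follows that
\begin{equation}\label{eq:mass}
\sum_{W'\text{ a neighbor of }W}\mu_1(W')\le\mu_{19}(W),
\end{equation}
and that $\mu_{19}(W)\le\mu_{37}(W')$ for every neighbor $W'$ of $W$.

Process $\mathcal W_i$ in order of non-increasing $\mu_1$. If $W'$ is a neighbor processed before $W$, then $I(W)\cap I(W')$ contains every integer $t$ with
\[ \lfloor\log\mu_1(W')\rfloor\le t-2i\le\lfloor\log\mu_{19}(W)\rfloor+1. \]
There are at least $1+\log(\mu_{19}(W)/\mu_1(W'))$ such integers. Uniformly random signs for $W$ agree with those of $W'$ on all of them with probability at most $\mu_1(W')/(2\mu_{19}(W))$. By \eqref{eq:mass}, these probabilities sum to at most $1/2$. We can therefore fix signs for $W$ that disagree somewhere with those of each earlier neighbor.

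Finally, let $u\in W$ and $v\in W'$ be as in the statement. Then $W,W'$ are neighbors, so they have opposite signs at some $t\in I(W)\cap I(W')$. There $|F_t(u)-F_t(v)|=2(1-\eps)\alpha_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Fix $\rho>0$ and let $S=\lceil\log_{1+\eps}M\rceil$. Apply Lemma \ref{lem:stars} at each scale $\alpha=\rho(1+\eps)^i/4$ with $0\le i<S$. For each subset $U$ that it provides, take the coordinate $d(\cdot,U)$.

Number the systems at each scale from $1$ to $s^2$, adding empty ones if needed. Split the scales according to the residue of $i$ modulo $q=\lceil\log_{1+\eps}(51/\eps)\rceil$. Each class has at most $\lceil S/q\rceil=O(\log n)$ scales. Apply Lemma \ref{lem:signs} for each class and each system number, and concatenate all the maps. The result is $1$-Lipschitz and has at most
\[ sS+s^2q\cdot O(\log n)\le(h/\eps)^{O(h)}\log n \]
coordinates.

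If $\rho<d(u,v)\le M\rho$, then $4\alpha<d(u,v)\le4(1+\eps)\alpha\le5\alpha$ at one of the scales. In both cases of Lemma \ref{lem:stars}, the images of $u$ and $v$ are at distance at least $2(1-\eps)\alpha\ge(\frac12-\eps)d(u,v)$. Lemma \ref{lem:window} gives distortion $(1+2\eps)/(\frac12-4\eps)\le2(1+20\eps)$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We scale every embedding so that its coordinates are $1$-Lipschitz. A \emph{signed coordinate} is a coordinate or its negative.

\begin{proof}[Proof of Theorem \ref{thm:logsq}]
Let $T=\lfloor(\log n)/4\rfloor$ and $N=4^T$.
\medskip

\noindent\textbf{Part \#1: The graph.} Start with one edge of length $1$, the edge of level $0$. For $i=0,\dots,T-1$, replace each edge $xy$ of level $i$, whose length is $\lambda=2^{-i}$, by the following \emph{diamond of level $i$}:
\begin{itemize}
\item a cycle $x,a,y,b$, whose four edges have length $\lambda/2$ and level $i+1$;
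\item $N$ paths $a,u_j,v_j,b$, each with edge lengths $\lambda/2,\lambda,\lambda/2$. These edges have no level and are never replaced.
\end{itemize}
The paths can be drawn inside the cycle, so the graph is planar. It has $2+(2N+2)(N-1)/3\le N^2\le n$ vertices.

The distance from $x$ to $y$ inside a diamond is $\lambda$, so a replacement changes no distance between existing vertices. When a diamond is created, $a$ and $b$ are non-adjacent and all their edges have length $\lambda/2$. Hence $d(a,b)=\lambda$. For $j\ne j'$, a path from $u_j$ to $v_{j'}$ passes through $a$ or $b$, and so
\[ d(u_j,v_{j'})=\min\{\lambda/2+d(a,b)+\lambda/2,\ \lambda/2+3\lambda/2\}=2\lambda. \]

\noindent\textbf{Part \#2: Each diamond uses many coordinates.} Call a coordinate $f$ \emph{active} on a diamond if $|f(a)-f(b)|\ge\eta\lambda$. For $j\ne j'$, some coordinate has
\[ |f(u_j)-f(v_{j'})|\ge2\lambda/D=(1+\eta)\lambda. \]
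It is active, since $d(u_j,a)+d(b,v_{j'})\le\lambda$. It also satisfies $|f(u_j)-f(u_{j'})|\ge\eta\lambda$, since $d(u_{j'},v_{j'})\le\lambda$. Thus the images of $u_1,\dots,u_N$ are $\eta\lambda$-separated in the active coordinates alone. They lie in a cube of side $\lambda$ centered at the image of $a$. Comparing volumes, the number of active coordinates is at least
\[ A=\frac{\log N}{\log(1+1/\eta)}=\frac{2T}{\log(1+1/\eta)}. \]

\noindent\textbf{Part \#3: Each coordinate serves few levels.} Fix a coordinate $f$. In every diamond,
\begin{equation}\label{eq:quad}
(f(x)-f(y))^2+(f(a)-f(b))^2\le\sum_{ww'\in\{xa,\,ay,\,yb,\,bx\}}(f(w)-f(w'))^2,
\end{equation}
because the two sides differ by $(f(x)+f(y)-f(a)-f(b))^2$. Let $e_i$ be the average of $4^i(f(x)-f(y))^2$ over the edges $xy$ of level $i$. Let $\beta_i$ be the fraction of diamonds of level $i$ on which $f$ is active. Averaging \eqref{eq:quad} gives $e_i+\eta^2\beta_i\le e_{i+1}$. Since $e_0\ge0$ and $e_T\le1$, we get $\sum_{i<T}\beta_i\le\eta^{-2}$.

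Sum this over the $k$ coordinates. By Part \#2, each level contributes at least $A$. Hence $TA\le k\eta^{-2}$, which is the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
Take two complete binary trees with unit edges, whose vertices $a_w$ and $b_w$ are indexed by the binary strings $w$ of length at most $t$. For each $w$ with $|w|<t$, add a \emph{cross edge} from $a_{w0}$ to $b_{w1}$ of length $4t-2r$, where $r=t-|w|-1$ is the height of its ends. To see that the graph is planar, draw the trees as mirror images, one above the other. The cross edge of $w$ then runs in the gap between the subtrees of $w0$ and those of $w1$.

Let $x,y\in\{0,1\}^t$. If $x$ precedes $y$ lexicographically, the cross edge of their longest common prefix shows that $d(a_x,b_y)\le4t$. On the other hand, $d(a_x,b_x)\ge4t+2$. Indeed, two cross edges already have total length at least $4t+4$. A path using only the cross edge of $w$ spends at least $2r+2$ in the trees, since $w0$ and $w1$ are not both prefixes of $x$.

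So each $x$ has a signed coordinate $f$ with $f(b_x)-f(a_x)\ge4t+1$. If $x$ precedes $y$ and both use $f$, then
\[ f(a_y)\le f(b_y)-4t-1\le f(a_x)-1. \]
The leaves $a_x$ are within $2t$ of each other, so $f$ serves at most $2t+1$ strings. Hence $2k(2t+1)\ge2^t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:h}]
Take the incidence graph between $[t]$ and its subsets of size $t/2$, with unit edges. It has treewidth at most $t$ and thus no $K_{t+2}$ minor. Each subset $B$ is at distance at least $4$ from its complement $\bar B$, so some signed coordinate has $f(\bar B)-f(B)>2$. If $B\ne C$, then $\bar B$ meets $C$ and $\bar C$ meets $B$. Hence every signed coordinate satisfies
\[ (f(\bar B)-f(C))+(f(\bar C)-f(B))\le4. \]
No signed coordinate can serve both $B$ and $C$, so $2k\ge\binom t{t/2}$.
\end{proof}

\section{Application: Almost Isometric Embeddings into $\ell_p$}

\begin{corollary}\label{cor:lp}
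Let $p=p(n)\in[2,\infty)$. The worst-case distortion of $n$-point planar metrics in $\ell_p$ tends to $1$ if and only if $p/\log\log n\to\infty$.
\end{corollary}

\begin{proof}
On $\R^k$, the norms $\ell_p$ and $\ell_\infty$ differ by a factor of at most $k^{1/p}$. For every fixed $\eps$, Theorem \ref{thm:near} therefore gives distortion $(1+\eps)(O_\eps(\log^2n))^{1/p}$. This tends to $1+\eps$ when $p/\log\log n\to\infty$.

The converse is the standard diamond argument \cite{NR03,LN04}. Raise \eqref{eq:quad} to the power $p/2$ and apply H\"older's inequality. This gives the same inequality for $p$th powers, with a factor $2^{p-2}$ on the right. Now take a $1$-Lipschitz embedding into $\ell_p$, with distortion $D$, of the graph in Theorem \ref{thm:logsq}. Summing over its coordinates and telescoping as in Part \#3 gives $TD^{-p}\le1$. Thus $D\ge\lfloor(\log n)/4\rfloor^{1/p}$.
\end{proof}

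\appendix

\section{Proof of Lemma \ref{lem:partition}}\label{app}

Let $\gamma=\delta/(4h)$ and $\kappa=R/\gamma\ge4h$. Subdivide $G$ so that every edge has length at most $\gamma$. As $h\ge4$, it remains $K_h$-minor-free. We first partition the vertices into connected \emph{blocks}, ordered by time of creation, and then cut the blocks into parts.

\paragraph{The blocks.} A recursive call receives a component $H$ of the subgraph induced by the unassigned vertices, together with a list of blocks. The first call receives $G$ and the empty list. Each call performs one of two steps.
\begin{itemize}
\item \emph{Retire.} Suppose that some listed block $Z$ is not adjacent to $H$. Remove one such $Z$ from the list. Call a vertex a \emph{source} if it is adjacent to $H$ and lies in a listed block younger than $Z$. Grow a shortest-path forest from the sources into $H$, and add each vertex at depth at most $2\gamma$ to the block of its root.
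\item \emph{Create.} Otherwise, pick a vertex of $H$. For each listed block, take a shortest path in $H$ from this vertex to some neighbor of that block. The union of these paths is the \emph{skeleton} of a new block $Y$, which is added to the list. If the list was empty, the skeleton is the single vertex. Write $H_Y=H$.
\end{itemize}
We then recurse, with the updated list, on each component of what remains of $H$. A creation shrinks $H$ and a retirement shortens the list, so the process ends.

By induction, blocks are connected, listed blocks are pairwise adjacent, and every block adjacent to $H$ is listed. In particular, a list never has more than $h-1$ blocks. Also $Y\subseteq H_Y$, and every outside neighbor of $H_Y$ lies in a block older than $Y$.

\paragraph{The parts.} A vertex added to $Y$ in a retirement is joined, inside $Y$ and within length $2\gamma$, to a vertex assigned in an ancestor call. Along a chain of calls, $Y$ grows only when an older block retires. Such a block was listed when $Y$ was created, so this happens at most $h-2$ times. Hence each vertex of $Y$ is within $2(h-2)\gamma$ of the skeleton, inside $Y$.

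Along each skeleton path, greedily choose \emph{centers} at least $\gamma$ apart, so that every vertex of the path is within $\gamma$ of a center. The parts of $Y$ are the trees of a shortest-path forest of $G[Y]$ rooted at the centers. Each has radius at most $2h\gamma=\delta/2$, which proves (1). Order the parts by the age of their blocks, oldest first, and arbitrarily within a block.

Fix a vertex $x$, and call a block \emph{reached} if $x$ $R$-reaches one of its parts. A walk witnessing this for $Y$ avoids older blocks, so it stays in $H_Y$. The centers of the parts of $Y$ that $x$ $R$-reaches are thus within $R+2h\gamma$ of $x$ in $H_Y$. Each of the at most $h$ skeleton paths is a shortest path of $H_Y$, so it contributes at most $2\kappa+4h+1\le4\kappa$ such centers. Hence $x$ $R$-reaches at most $4h\kappa$ parts of any one block.

\paragraph{Retirements cost length.} Let $H_1\supseteq\dots\supseteq H_\tau$ be the regions of the calls that contain $x$, and number their steps $1,\dots,\tau$. Every reached block $Y$ has $x\in H_Y$, so it is created in one of these steps. From now on we consider only blocks created in these steps. The \emph{life} of a block is the half-open interval from the step that creates it to the step that retires it. Blocks not retired in these steps are given distinct retirement times after $\tau$. At most $h-1$ lives share a point, and at most $h-1$ blocks retire at time $\tau$ or later.

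Let $\pi$ be a walk from $x$ witnessing that $Y$ is reached. Call a step $t<\tau$, which retires a block $Z$, a \emph{barrier for $Y$} if
\begin{itemize}
\item $Y$ retires at time at most $t$, and
\item every block that is listed after step $t$ and is older than $Z$ is also older than $Y$.
\end{itemize}
We claim that there are at most $\kappa$ barriers for $Y$.

Consider a barrier $t$. No vertex of $H_t$ is ever added to $Y$, so $\pi$ leaves $H_t$. Its first vertex $w$ outside $H_t$ lies in a listed block other than $Z$. That block is not older than $Y$, so it is younger than $Z$, and $w$ is a source in step $t$. The vertex preceding the first exit of $\pi$ from $H_{t+1}$ was not assigned in step $t$. Hence $\pi$ travels more than $2\gamma$ from that vertex to $w$. Since edges have length at most $\gamma$, the walk travels more than $\gamma$ between its first vertex outside $H_{t+1}$ and its first vertex outside $H_t$. The regions are nested, so these portions of $\pi$ do not overlap for different $t$. As $\pi$ has length at most $\kappa\gamma$, the claim follows.

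\paragraph{Counting the reached blocks.} We show by induction on $j$ that if $\mathcal Y$ is a set of blocks that are consecutive in age, and no $j+1$ of their lives share a point, then at most $(\kappa+h)^j-1$ of them are reached. For $j=0$ the set is empty.

For $j\ge1$, call a member of $\mathcal Y$ a \emph{record} if it retires after all older members of $\mathcal Y$. Let $Z_1,Z_2,\dots$ be the records, oldest first. Let $\mathcal Y_i$ consist of the members created after $Z_i$ and before the next record, if there is one. Their lives lie inside the life of $Z_i$. By induction, $\{Z_i\}\cup\mathcal Y_i$ therefore contains at most $(\kappa+h)^{j-1}$ reached blocks.

Suppose that some $Y\in\{Z_i\}\cup\mathcal Y_i$ is reached. If $i'\ge i$ and $Z_{i'}$ retires at a time $t<\tau$, then $t$ is a barrier for $Y$. Indeed, $Y$ retires no later than $Z_{i'}$. Moreover, a block that is older than the record $Z_{i'}$ and outlives it is not in $\mathcal Y$, so it is older than all of $\mathcal Y$. It follows that there are at most $\kappa+h-1$ records with index at least $i$. Thus at most $\kappa+h-1$ of the sets $\{Z_i\}\cup\mathcal Y_i$ contain a reached block. Since $(\kappa+h-1)(\kappa+h)^{j-1}\le(\kappa+h)^j-1$, the induction is complete.

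Taking $j=h-1$, the number of parts that $x$ $R$-reaches is at most
\[ 4h\kappa\,(\kappa+h)^{h-1}\le2h(2\kappa)^h=2h(8hR/\delta)^h. \]
This proves (2). \qed

\end{document}
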